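\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\tH}{\widetilde H}
\newcommand{\tR}{\widetilde R}

\title[Sharp dispersive estimates in higher dimensions]{Dispersive estimates for higher dimensional Schr\"odinger operators with threshold eigenvalues: sharp decay and smoothness of the potential}
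\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^1(\R^n)\to L^\infty(\R^n)$ decay of $e^{itH}P_{ac}$ for $H=-\Delta+V$ in all dimensions $n\ge5$, allowing an eigenvalue at zero. Let $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>2$. At bounded energies the evolution is a finite rank operator plus a remainder of size
\[
|t|^{-n/2},\qquad |t|^{-n/2}\log|t|,\qquad |t|^{1/2-\beta},
\]
according as $\beta$ is greater than, equal to, or less than $\frac{n+1}2$. No weights are needed, and all three rates are attained. If $\beta>\frac{n+1}2$ and $\la x\ra^\beta V\in C^{(n-3)/2}$, the full evolution obeys the free bound $|t|^{-n/2}$ if and only if $\int V\psi=\int x_jV\psi=0$ for all zero energy eigenfunctions $\psi$ and all $j$. Neither exponent can be lowered. When zero is regular the estimates also hold for $n=4$.
\end{abstract}

\maketitle

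\section{Introduction}

The kernel of the free propagator $e^{-it\Delta}$ on $\R^n$ has modulus $|4\pi t|^{-n/2}$. For $H=-\Delta+V$ with a real decaying potential, and $P_{ac}$ the projection onto its absolutely continuous subspace, one asks when
\begin{equation}\label{disp}
\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}.
\end{equation}
The first such estimate is due to Journ\'e, Soffer and Sogge \cite{JSS}. Write $\la x\ra=(1+|x|^2)^{1/2}$ and suppose that $|V(x)|\les\la x\ra^{-\beta}$. In dimensions $n\ge4$ there are three possible obstacles to \eqref{disp}.

The first is roughness of $V$, which is felt at high energy. Goldberg and Visan \cite{GV} showed that \eqref{disp} can fail for compactly supported $V\in C^\alpha$ whenever $\alpha<\frac{n-3}2$. Cardoso, Cuevas and Vodev \cite{CCV1} proved it for $\alpha>\frac{n-3}2$ when $n=4,5$, and Erdo\u{g}an and Green \cite{EG} for $\alpha=\frac{n-3}2$ when $n=5,7$. The results available in general dimension \cite{JSS,Ya2,FY,CCV2} ask for more smoothness, and \cite{CCV2} records the expectation that any $\alpha>\frac{n-3}2$ suffices.

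The second is slow decay. When zero is a regular point, Moulin and Vodev \cite{MV}, building on \cite{Vo}, proved the low energy estimate, and \eqref{disp} with a loss of $\frac{n-3}2$ derivatives, for $\beta>\frac{n+2}2$. They conjectured that $\beta>\frac{n+1}2$ is enough.

The third is an eigenvalue at zero. Jensen \cite{Je} found that for $n\ge5$ this reduces the local decay to $|t|^{2-n/2}$. Goldberg and Green \cite{GG1,GG2} obtained the corresponding low energy $L^1\to L^\infty$ bounds. In odd dimensions their main theorem gives the rate $|t|^{2-n/2}$ for $\beta>n$, the rate $|t|^{1-n/2}$ for $\beta>n+4$ under one orthogonality condition, and $|t|^{-n/2}$ for $\beta>n+8$ under two. In the middle case the $O(|t|^{-n/2})$ remainder is estimated only with weights. Related bounds follow from the $L^p$ theory of wave operators \cite{GG3,Ya3,EGL}. The recent classification of Cheng, Miao and Yao \cite{CMY} yields the low energy form of \eqref{disp} for $\beta>n+4$, provided that the harmonic second moments of $V\psi$ vanish as well.

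We find the sharp conditions for all three obstacles. Throughout, $V$ is real, $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>2$, and
\[
\omega(t)=\begin{cases}\la t\ra^{-n/2}&\beta>\frac{n+1}2,\\ \la t\ra^{-n/2}\log(2+|t|)&\beta=\frac{n+1}2,\\ \la t\ra^{1/2-\beta}&2<\beta<\frac{n+1}2.\end{cases}
\]
Let $G_0=(-\Delta)^{-1}$. Zero is \emph{regular} if $I+VG_0$ is invertible on $L^1$. For $n\ge5$ this means that $\ker H=\{0\}$. The \emph{order} of $\psi\in\ker H$ is $0$ if $\int V\psi\ne0$, is $1$ if $\int V\psi=0$ but $\int xV\psi\neq0$, and is $2$ otherwise. Let $k$ be the least order occurring in $\ker H$, with $k=2$ in the regular case. For a real orthonormal basis $\psi_1,\dots,\psi_r$ of $\ker H$ put $P_eg=\sum_j\psi_j\int\psi_jg$.

\begin{theorem}\label{thm:reg}
If $n\ge4$ and zero is regular, then for every $\chi\in C_c^\infty(\R)$,
\[
\|e^{itH}\chi(H)P_{ac}\|_{L^1\to L^\infty}\les\omega(t).
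\]
\end{theorem}

In the remaining statements $\chi\in C_c^\infty(\R)$ is real and equal to one near zero. Its support need not be small.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $r=\dim\ker H\ge1$. All norms and error terms below are from $L^1$ to $L^\infty$.
\begin{enumerate}
\item There is an operator $F_t$ of rank at most $2r$ such that
\[
\|F_t\|\les\la t\ra^{2-k-\frac n2}+\omega(t),\qquad\|e^{itH}\chi(H)P_{ac}-F_t\|\les\omega(t).
\]
In particular $\|e^{itH}\chi(H)P_{ac}\|\les\la t\ra^{-n/2}$ if $k=2$ and $\beta>\frac{n+1}2$.
\item If $k\le1$ and $\beta>\frac{n-3}2+k$, then as $|t|\to\infty$,
\[
e^{itH}\chi(H)P_{ac}=(4\pi)^{-\frac n2}(-it)^{2-k-\frac n2}\,\Pi_k+o(|t|^{2-k-\frac n2}),
\]
where $\Pi_k$ is the nonzero operator given by
\[
\Pi_0=\frac{4\,P_eV\otimes P_eV}{(n-2)(n-4)},\qquad\Pi_1=\frac2{n(n-2)}\sum_{l=1}^nP_e(x_lV)\otimes P_e(x_lV).
\]
\item If $k=0$ and $\beta\ge\frac{n-1}2$, then for $|t|\ge1$ the operator $e^{itH}\chi(H)P_{ac}$ is within $O(|t|^{1-n/2})$ of an operator of rank one.
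\end{enumerate}
\end{theorem}

This contains all three parts of \cite[Theorem 1.2]{GG1}, for both parities of $n$ and without weights. At high energy no assumption about zero is needed. Here $C^s$ denotes the usual H\"older space of bounded functions; for integer $s$ it consists of functions with $s$ bounded continuous derivatives.

\begin{theorem}\label{thm:high}
Let $n\ge4$ and $\beta>\frac{n+1}2$. For all $t\neq0$,
\[
\|e^{itH}\la H\ra^{-\frac{n-3}4}(1-\chi(H))P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}.
\]
If $\la x\ra^\beta V\in C^{(n-3)/2}$, the factor $\la H\ra^{-(n-3)/4}$ may be omitted.
\end{theorem}

\begin{corollary}\label{cor:full}
Let $\beta>\frac{n+1}2$ and $\la x\ra^\beta V\in C^{(n-3)/2}$. For $n\ge5$, the estimate \eqref{disp} holds for all $t\ne0$ if and only if $k=2$. For $n=4$ it holds if zero is regular.
\end{corollary}

The corollary is immediate from the three theorems. Its smoothness hypothesis is sharp by \cite{GV}. The decay hypotheses are sharp by the next result.

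\begin{theorem}\label{thm:sharp}
Let $n\ge5$ and $2<\beta\le\frac{n+1}2$. Prescribe that zero be regular, or that it be an eigenvalue with a given $k\in\{0,1,2\}$. There is such a potential, with all derivatives of $\la x\ra^\beta V$ bounded, for which
\[
\limsup_{t\to\infty}\ \omega(t)^{-1}\|e^{itH}\chi(H)P_{ac}\|_{L^1\to L^\infty}>0.
\]
The same holds with $\chi(H)$ omitted, and for $n=4$ in the regular case.
\end{theorem}

Thus, for $\beta>2$, the bounded energy rate $|t|^{2-k-n/2}$ holds for all potentials with a given $k$ exactly when
\[
\beta\ge\tfrac{n-3}2\quad(k=0),\qquad\beta\ge\tfrac{n-1}2\quad(k=1),\qquad\beta>\tfrac{n+1}2\quad(k=2).
\]
Theorems \ref{thm:reg} and \ref{thm:high} also prove the $L^1\to L^\infty$ estimate conjectured in \cite[Remark 3]{MV}. We do not treat the weighted $L^2\to L^\infty$ estimate conjectured there, nor threshold obstructions for $n=4$. Sharpness refers to the scale of pointwise weights above; scaling-critical classes of potentials are not considered.

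With $R^\pm(\lambda^2)=(H-\lambda^2\mp i0)^{-1}$, the starting point is Stone's formula
\begin{equation}\label{Stone}
e^{itH}\chi(H)P_{ac}=\frac1{\pi i}\int_0^\infty e^{it\lambda^2}\chi(\lambda^2)\lambda\,[R^+(\lambda^2)-R^-(\lambda^2)]\,d\lambda.
\end{equation}
We rescale each dyadic range of $\lambda$ to $\lambda\approx1$ and then add the potential one dyadic shell at a time, instead of expanding the resolvent in powers of $\lambda$. At high energy we also add it one Fourier annulus at a time. A smooth potential deflects a fast wave only through a small angle, and the resulting gain makes this second sum converge.

Several ingredients are borrowed. The function spaces are variants of those of Agmon and H\"ormander \cite{AH}. Factoring out $e^{\pm i\lambda|x|}$ is Yajima's device, as used in \cite{GG1}. Mollifying $V$ at an energy dependent scale appears in \cite{CCV2}. Removing a kernel by a finite rank perturbation is in the spirit of \cite{JN}, and Wiener's lemma was used for dispersive estimates in \cite{Go,BG}. Unweighted finite rank corrections were obtained in three dimensions in \cite{ES,Ya1}. Our examples are large scale relatives of the oscillating potentials of \cite{GV}.

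Section \ref{sec:res} contains the estimate at unit frequency. Section \ref{sec:low} proves Theorems \ref{thm:reg} and \ref{thm:main}, and Section \ref{sec:high} proves Theorem \ref{thm:high}. Section \ref{sec:spec} describes the zero eigenspace and constructs the examples. Two oscillatory integral lemmas are deferred to Section \ref{sec:ests}.

\section{Resolvent estimates at unit frequency}\label{sec:res}

We write $d=\frac{n-1}2$ and $(f,g)=\int fg$. Transposes refer to this bilinear pairing. In this section $\lambda\in[\frac12,2]$, $\partial=\partial_\lambda$, $R_0^\pm=R_0^\pm(\lambda^2)$ is the free resolvent, and $D_0=R_0^+-R_0^-$.

The letters $K,L,M$ range over $1,2,4,\dots$. Let $B_L=[-L,L)^n$, $A_1=B_1$ and $A_L=B_L\setminus B_{L/2}$ for $L\geq 2$. With $Q$ running over unit lattice cubes, set
\begin{align*}
\|h\|_{Y_j}&=\sum_LL^{j+\frac12}\Big(\sum_{Q\subset A_L}\|h\|_{L^1(Q)}^2\Big)^{1/2},\\
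\|u\|_Z&=\sup_LL^{-\frac12}\Big(\sum_{Q\subset A_L}\|u\|_{L^\infty(Q)}^2\Big)^{1/2}.
\end{align*}
Put $Y=Y_0$, so that $Z=Y^*$. Directly from the definitions,
\begin{equation}\label{basic}
\|\one_{A_L}u\|_Y\le L\|\one_{A_L}u\|_Z,\qquad\|\one_{B_L}\la\cdot-x\ra^{-d}\|_Z\les\Big(\frac L{L+|x|}\Big)^d.
\end{equation}

A \emph{wave kernel} is one of the form $\cF(z,y)=e^{\pm i\lambda|z-y|}b(\lambda,z-y)$, where each $\partial^jb$ is bounded and $|\partial^j\partial_x^\alpha b(\lambda,x)|\les|x|^{-d-|\alpha|}$ for $|x|\ge1$. By the standard properties of Hankel functions, $D_0$ is a sum of two wave kernels, and $R_0^\pm=\cN^\pm+\cF^\pm$ with $\cF^\pm$ a wave kernel and
\[
|\partial^j\cN^\pm(z,y)|\les|z-y|^{2-n}\one_{|z-y|\le1}.
\]
The operators $\partial^j\cN^\pm$ are bounded on $Y$. The following lemma is proved in Section \ref{sec:ests}.

\begin{lemma}\label{lem:wave}
For a wave kernel $\cF$ and $j\ge0$,
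\begin{align}
\|\one_{A_M}\partial^j\cF\,\one_{A_K}\|_{Y\to Z}&\les\max(M,K)^j,\label{wave1}\\
\|\one_{A_M}\partial^j(e^{\mp i\lambda|z|}\cF)\one_{A_K}\|_{Y\to Z}&\les K^j\qquad\text{if }K\le M.\label{wave2}
\end{align}
\end{lemma}

\begin{defin}
A perturbation $W=W_c+\sum_LW_L$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $W_L$ is a complex function supported in $A_L$, with $|W_L|\le w_L$ and $\kappa:=1+\sum_Lw_LL^2<\infty$.
\item The \emph{core} $W_c$ is either zero, or an operator $W_c=W_c^T=\one_{B_{L_0}}W_c\one_{B_{L_0}}$ with
\[
\|W_cu\|_1\le\int_{B_{L_0}}w|u|,\qquad\sup_x\int_{B_{L_0}}w(z)|z-x|^{2-n}\,dz\le C_0
\]
for some $w\ge0$. In the latter case $W_L=0$ for $L\le L_0$.
\item Let $W^L=W_c+\sum_{K\le L}W_K$, with $W^{1/2}=W_c$ and $W^\infty=W$. The inverses $\Omega_L^\pm=(I+W^LR_0^\pm)^{-1}$ exist on $Y$ and have norm at most $C_0$, for all $L$ and $\lambda$.
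\end{enumerate}
\end{defin}

\begin{defin}
A distribution $f$ is a \emph{source at $x$ with aperture} $\theta\in(0,1]$ if each of $R_0^\pm f$ and $D_0f$ is a sum of boundedly many terms $e^{i\lambda\varphi(z)}b(\lambda,z)$ of the following kind. The phase $\varphi$ is $0$, $\pm|z-x|$, or $(z-x)\cdot e$ with $|e|=1$, and
\begin{gather*}
|\partial^jb|\les_j g(z)+|z-x|^{2-n}\one_{|z-x|\le1},\\
\|\one_{B_L}g\|_Z\les p_L:=\min\Big(\theta,\frac L{L+|x|}\Big)^d\quad\text{for all }L.
\end{gather*}
The singular term is allowed only when $\theta=1$, and never in $D_0f$.
\end{defin}

By \eqref{basic}, $\delta_x$ is a source with aperture $1$. For $n\ge5$ and $|\alpha|\le2$ so is $\partial_z^\alpha G_0\delta_x$, where we read
\begin{equation}\label{conv}
R_0^\pm G_0=\lambda^{-2}(R_0^\pm-G_0),\qquad D_0G_0=\lambda^{-2}D_0.
\end{equation}
Indeed $\partial_z^\alpha(R_0^\pm-G_0)(z,x)=O(|z-x|^{4-n-|\alpha|})$ near the diagonal. We call these \emph{point sources}. The \emph{index} of $\delta_x$ is $0$, and that of $\partial_z^\alpha G_0\delta_x$ is $2-|\alpha|$.

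Let $f,f'$ be sources at $x,x'$, with associated numbers $p_L,p_L'$. Write $\Omega^\pm=\Omega_\infty^\pm$ and $\Omega^\pm f=f-\Omega^\pm WR_0^\pm f$, and likewise for $\Omega_L^\pm$. Define
\[
S_W=(D_0\Omega^+f,\Omega^-f'),\qquad I_W=\int e^{iT\lambda^2}a(\lambda)S_W(\lambda)\,d\lambda,
\]
where $a$ lies in a bounded subset of $C_c^\infty([\frac12,2])$. For $-\Delta+W$ the resolvent identity gives $R^+-R^-=(\Omega^-)^TD_0\Omega^+$. So for $f=\delta_x$ and $f'=\delta_{x'}$, the quantity $S_W$ is the kernel of $R^+-R^-$. It is continuous in $(x,x')$.

\begin{prop}\label{prop:unit}
Let $W$ be admissible and $T\ge1$. The constants below depend on $C_0$ and $L_0$, and grow at most like a power $\kappa^{C(n)}$.
\begin{enumerate}
\item[(a)] $|S_W-S_0|\les\|WR_0^+f\|_Y+\|WR_0^-f'\|_Y\les1$. For point sources $|S_0|\les1$.
\item[(b)] There is $c_0>0$ such that
\[
|I_W-I_{W_c}|\les T^{-\frac12}\sum_Lw_LL\,p_Lp_L'\Theta_L\les T^{-\frac12}\sum_Lw_LL\min(1,L/T)^d,
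\]
where $\Theta_L=1$ if $L+|x|+|x'|\ge c_0T$, and $\Theta_L=(L/T)^n$ otherwise.
\item[(c)] For point sources,
\[
|I_{W_c}|\les T^{-n}+T^{-\frac n2}\sum_\varrho\one_{T/2\le\varrho\le8T},
\]
where $\varrho$ takes the values $|x-x'|$, $|x|$, $|x'|$, $|x|+|x'|$ and $\big||x|-|x'|\big|$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows on expanding $S_W$, since $D_0:Y\to Z$ by \eqref{wave1}, $D_0f\in Z$, and $\|WR_0^\pm f\|_Y\les1$ by \eqref{basic}.

For the rest fix $L$, with $L\ge L_0$ if there is a core, and let $N=n+1$. For functions $h(\lambda,z)$ supported in $B_L$ put
\[
\|h\|_\cS=\sup_\lambda\Big(\|h\|_{Y_1}+\sum_{j=1}^NL^{1-j}\|\partial^jh\|_Y\Big).
\]

\emph{Step 1: operators on $\cS$.} By \eqref{basic} and \eqref{wave1},
\begin{equation}\label{block}
\|W_M\partial^jR_0^\pm\one_{A_K}\|_{Y\to Y}\les w_MM\max(M,K)^j.
\end{equation}
The same holds for $D_0$, and for the core with $M$ and $w_M$ replaced by $1$. Let $A$ be $W^{L'}R_0^\pm$ or $W^{L'}D_0$ with $L'\le L$. Summing \eqref{block} in $M$, and using $\max(M,K)\le MK$, we find that on functions supported in $B_L$
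\[
\|A\|_{Y\to Y_1}\les1,\qquad\|\partial^jA\|_{Y\to Y}\les L^j,\qquad\|\partial^jA\|_{Y_1\to Y}\les L^{j-1}\quad(j\ge1).
\]
Hence $A$ is bounded on $\cS$. Take $A=W^{L'}R_0^\pm$ and $\Omega=(I+A)^{-1}$. The identity $\Omega=I-A\Omega$ shows that $\Omega$ preserves support in $B_L$ and is bounded on $Y_1$. If $g=\Omega h$, then
\[
\partial^jg=\Omega\Big(\partial^jh-\sum_{i=1}^j\binom ji\partial^iA\,\partial^{j-i}g\Big).
\]
By induction, using the $Y_1\to Y$ bound for $i=j$, the operator $\Omega$ is bounded on $\cS$. The same induction gives $\|\partial^j\Omega\|_{Y\to Y}\les L^j$ on functions supported in $B_L$.

For a term $e^{i\lambda\varphi}b$ of a source we have $|\varphi(z)-\varphi(0)|\le|z|$. So on $A_M$ each derivative of $e^{i\lambda(\varphi-\varphi(0))}b$ costs a factor $M$, and \eqref{basic} gives
\begin{equation}\label{srcS}
\|W^{L'}e^{i\lambda(\varphi-\varphi(0))}b\|_\cS\les p_L.
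\end{equation}
The singular part of $b$ contributes to \eqref{srcS} only when $|x|\les L$, and then $p_L\approx1$. Consequently
\begin{equation}\label{struct}
\Omega_{L'}^\pm f=f+\sum e^{i\lambda\varphi(0)}h,\qquad\|h\|_\cS\les p_L,
\end{equation}
with boundedly many terms.

\emph{Step 2: adding one shell.} We have $\Omega_Lf-\Omega_{L/2}f=-\Omega_LW_LR_0\Omega_{L/2}f$ for either sign. Therefore $S_{W^L}-S_{W^{L/2}}$ is the sum of $-(W_Lu,v)$, where
\[
u=R_0^+\Omega_{L/2}^+f,\qquad v=(\Omega_L^+)^TD_0\Omega_L^-f',
\]
and a term of the same form with the sources and signs exchanged. The second term is treated in the same way as the first.

Call a function \emph{tame of size $p$} if on $A_L$ it is a sum of boundedly many terms $e^{i\lambda\Psi(z)}b$ with $\Psi$ real and
\[
|\Psi|\les L+|x|+|x'|,\qquad\|\one_{A_L}\partial^jb\|_Z\les pL^{(j-1)_+}\quad(j\le N).
\]
The point is that the first derivative costs nothing. If $\cF$ is a wave kernel, then $\cF h$ is tame of size $\|h\|_\cS$ with $\Psi=\pm|z|$. This follows from \eqref{wave2} and the Leibniz rule, using the $Y_1$ norm of $h$ when all derivatives fall on the kernel.

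Apply $W_LR_0^+$ to \eqref{struct}. The nonsingular part of $R_0^+f$ and the terms $\cF^+h$ are tame of size $p_L$. The singular part and the terms $\cN^+h$ are estimated directly in $Y$. We obtain
\begin{equation}\label{uform}
W_Lu=\sum e^{i\lambda\Psi(z)}b,\qquad\|\partial^jb\|_Y\les w_LL\,p_LL^{(j-1)_+},
\end{equation}
with the same bound on $\Psi$.

Next we show that $v$ is tame of size $p_L'$. By Step 1 and \eqref{wave1}, $D_0\Omega_L^-f'$ is a sum of terms $e^{i\lambda c}v_0$ with constants $|c|\le|x'|$, where $v_0$ is tame of size $p_L'$ and
\[
\|\one_{B_L}\partial^jv_0\|_Z\les p_L'L^j,\qquad\|W^Lv_0\|_\cS\les p_L'.
\]
Let $v_1=(\Omega_L^+)^Tv_0$. By duality $\|\one_{B_L}\partial^jv_1\|_Z\les p_L'L^j$. Also $W^Lv_1=\Omega_L^+W^Lv_0$ has $\cS$ norm $O(p_L')$. Now
\[
v_1=v_0-\cF^+W^Lv_1-\cN^+W^Lv_1,
\]
and the first two terms are tame. For the third, only the shells $M\approx L$ lie within distance one of $A_L$, apart from the core when $L\les L_0$. Thus $\one_{A_L}\partial^j\cN^+W^L$ has norm $O(L^{-2})$ on $Z$, and this term is tame too.

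\emph{Step 3: integration in $\lambda$.} By \eqref{uform} and the tameness of $v$, $(W_Lu,v)$ is a sum of terms
\[
\int_{A_L}e^{i\lambda\Psi(z)}b(\lambda,z)\,dz,\qquad\int_{A_L}|\partial^jb|\,dz\les w_LL\,p_Lp_L'L^{(j-1)_+}.
\]
For fixed $z$, van der Corput's lemma gives
\[
\Big|\int e^{i(T\lambda^2+\lambda\Psi)}ab\,d\lambda\Big|\les T^{-1/2}\int|\partial(ab)|\,d\lambda.
\]
If $L+|x|+|x'|<c_0T$ with $c_0$ small, then $|2T\lambda+\Psi|\ge T/2$. In that case $N$ integrations by parts give the factor $T^{-N}L^{N-1}\le T^{-1/2}(L/T)^n$ instead. Integrate in $z$ and sum in $L$, noting that $S_{W^L}\to S_W$ uniformly. This proves the first inequality in (b). The second follows from
\begin{equation}\label{pp}
p_Lp_L'\les\Big(\frac L{L+|x|+|x'|}\Big)^d.
\end{equation}

For (c), the free term $S_0$ is a derivative of $D_0(x,x')$ times a power of $\lambda$. Together with \eqref{struct} for $L=L_0$, this shows that $S_{W_c}$ is a sum of terms $e^{\pm i\lambda\varrho}b(\lambda)$ with $|\partial^jb|\les\la\varrho\ra^{-d}$, where $\varrho$ is zero or one of the listed values. If $T/2\le\varrho\le8T$, van der Corput's lemma gives $T^{-1/2-d}=T^{-n/2}$. Otherwise the phase has derivative at least $T/2$ in modulus, and we integrate by parts.
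\end{proof}

\section{Dispersive estimates: bounded energies}\label{sec:low}

\subsection{The regular case}
We allow $W=V+\Phi$, where $\Phi=\sum_j\phi_j\otimes\phi_j$ is a finite sum, possibly empty, with real $\phi_j\in C_c^\infty$. For $\mu\in2^{\mathbb Z}$, let $W^{(\mu)}$ be $\mu^{-2}W$ conjugated by the dilation $u\mapsto u(\cdot/\mu)$. Thus $V^{(\mu)}(z)=\mu^{-2}V(z/\mu)$.

\begin{lemma}\label{lem:adm}
\textup{(i)} If $I+WG_0$ is invertible on $L^1$, then $W^{(\mu)}$ is admissible uniformly for small $\mu$, with $L_0=1$ and $w_L\les\mu^{\beta-2}L^{-\beta}$.

\textup{(ii)} For each fixed $\mu$, $V^{(\mu)}$ is admissible with $w_L\les L^{-\beta}$.
\end{lemma}

\begin{proof}
(i) Take $W_c=\one_{B_1}W^{(\mu)}$ and $w=C\mu^{-2}\la z/\mu\ra^{-\beta}$. The bound on $\int w(z)|z-x|^{2-n}dz$ is scale invariant, and holds because $\beta>2$. With $\eps=\min(\beta-2,\frac12)$ we have $w\les\mu^\eps|z|^{-2-\eps}$, so
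\begin{equation}\label{small}
\sup_x\int_{B_1}w(z)\big(1+|z-x|^{3-n}\big)\,dz\les\mu^\eps.
\end{equation}
For $|z-y|\les1$ we have $|(R_0^\pm-G_0)(z,y)|\les|z-y|^{3-n}$. Hence \eqref{small}, \eqref{wave1} and \eqref{block} give, uniformly in $L$,
\[
\|W^LR_0^\pm-W_cG_0\one_{B_2}\|_{Y\to Y}\les\mu^\eps.
\]
On $L^1$, the operator $I+W^{(\mu)}G_0$ is isometrically conjugate to $I+WG_0$, and it differs from $I+W_cG_0$ by $O(\mu^\eps)$. So $I+W_cG_0$ has a uniformly bounded inverse on $L^1$, which preserves $L^1(B_2)$. The operator $I+W_cG_0\one_{B_2}$ on $Y$ is the direct sum of its restriction to $L^1(B_2)$ and the identity. A Neumann series completes the proof.

(ii) We may take $\mu=1$. Fix $\frac12<\sigma<\beta-\frac12$, and let $A=VR_0^\pm$ and $L^{2,\sigma}=\la x\ra^{-\sigma}L^2\subset Y$. By the limiting absorption principle and the absence of positive eigenvalues \cite{Ag,Ka}, $I+A$ is invertible on $L^{2,\sigma}$, locally uniformly in $\lambda>0$.

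The operator $V\cF^\pm$ maps $Y$ to $L^{2,\sigma}$, and $V\cN^\pm$ is bounded on both spaces. For $m>n$, the kernel of $(V\cN^\pm)^m$ is $O(\la z\ra^{-\beta})$ and supported in $|z-y|\le m$. Hence $A^m:Y\to L^{2,\sigma}$. It follows that $I+A$ is injective on $Y$, with inverse $\sum_{j<m}(-A)^j+(I+A)^{-1}(-A)^m$. By \eqref{block} the truncations of $V$ at $L\ge L_0$ have uniformly bounded inverses once $L_0$ is large. Take $W_c=\one_{B_{L_0}}V$.
\end{proof}

In case (i), the compact perturbation $I+WR_0^\pm$ of the identity is injective on $L^{2,\sigma}\subset Y$ for small $\lambda>0$. So $-\Delta+W$ is purely absolutely continuous on an interval $(0,E_1)$, and \eqref{Stone} applies there.

Choose $\chi_*\in C_c^\infty([\frac12,2])$ with $\sum_\mu\chi_*(\lambda/\mu)=1$. Pair \eqref{Stone} for $-\Delta+W$ with point sources at $x,x'$ whose indices add up to $\nu\in\{0,\dots,4\}$. When $n=4$ only $\nu=0$ occurs. By scaling, the piece with the cutoff $\chi_*(\lambda/\mu)$ equals
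\begin{equation}\label{piece}
\mu^{n-\nu}I_{W^{(\mu)}},\qquad\text{with }T=t\mu^2\text{ and sources at }\mu x,\ \mu x'.
\end{equation}
Set $\rho_\nu(t)=\la t\ra^{(\nu-n)/2}+\omega(t)$, so that $\rho_0\approx\omega$.

\begin{prop}\label{prop:sum}
Suppose $I+WG_0$ is invertible on $L^1$, and either $\Phi=0$ or $\chi$ is supported close to zero. Then the moduli of the pieces \eqref{piece} have sum $O(\rho_\nu(t))$, uniformly in $x,x'$. If $\nu>0$ and $\Lambda\ge1$, the pieces with $\mu|t|^{1/2}\notin[\Lambda^{-1},\Lambda]$ contribute
\[
O\big((\Lambda^{-1}+o(1))|t|^{(\nu-n)/2}+\omega(t)\big)\qquad\text{as }|t|\to\infty.
\]
\end{prop}

\begin{proof}
By conjugation we may take $t>0$. Pieces with $T\le1$ are $O(\mu^{n-\nu})$ by Proposition \ref{prop:unit}(a), and $n-\nu\ge1$. This handles $\mu\le t^{-1/2}$.

For $T\ge1$ we have $T^{-1/2}\sum_LL^{1-\beta}\min(1,L/T)^d\approx\omega(T)$. So parts (b) and (c) bound \eqref{piece} by
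\[
\mu^{-\nu}t^{-\frac n2}\sum_\varrho\one_{t\mu/2\le\varrho\le8t\mu}+\mu^{n-\nu}(t\mu^2)^{-n}+\mu^{n-\nu+\beta-2}\omega(t\mu^2),
\]
where the five numbers $\varrho$ do not depend on $\mu$. For $\nu=0$ the first term is nonzero for only $O(1)$ values of $\mu$. For $\nu>0$ it is dominated by a geometric series, as is the second term for every $\nu$. Summing from $\mu=t^{-1/2}$, or from $\Lambda t^{-1/2}$, gives the asserted bounds for these two terms.

The third term is $O(\mu^q\omega(t))$, with $q=n-\nu+\beta-2-\min(n,2\beta-1)$. If $q>0$ its sum over $\mu\les1$ is $O(\omega(t))$. If $q\le0$ its sum over $t^{-1/2}\le\mu\les1$ is $O(\la t\ra^{-(n-\nu+\beta-2)/2}\log^2(2+t))$, which is $o(t^{(\nu-n)/2})$.
\end{proof}

The case $\Phi=0$, $\nu=0$ is Theorem \ref{thm:reg}. A cutoff supported away from zero involves only finitely many $\mu$. By Lemma \ref{lem:adm}(ii) it contributes $O(\omega(t))$ whether or not zero is regular. So in proving Theorem \ref{thm:main} we may shrink the support of $\chi$ freely.

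\subsection{An eigenvalue at zero}
Let $n\ge5$. Choose real $\phi_j\in C_c^\infty$ with $(\phi_i,\psi_j)=\delta_{ij}$, and let $W=V+\Phi$ and $\tH=-\Delta+W$. Then $\tH\psi_j=\phi_j$. By Lemma \ref{lem:spec} below, $I+WG_0$ is invertible on $L^1$ and $\tH$ has no eigenvalues in a small interval $(-E_1,0]$.

Let $\gamma_j$ be $2$ minus the order of $\psi_j$, and let $\gamma=2-k\ge\gamma_j$. The same lemma gives finite measures $m_{j\alpha}$ with
\begin{equation}\label{measures}
h_j:=-V\psi_j=\sum_{|\alpha|=2-\gamma_j}\partial_z^\alpha m_{j\alpha},\qquad\psi_j=G_0h_j.
\end{equation}
Since $(I+WG_0)h_j=\phi_j$, we have
\[
\lambda^{-2}\Omega^\pm\phi_j=\lambda^{-2}h_j-\Omega^\pm W\lambda^{-2}(R_0^\pm-G_0)h_j.
\]
Replacing $\phi_j$ by $\psi_j$ multiplies the spectral measure of $\tH$ by $\lambda^{-2}$. In view of \eqref{conv} and \eqref{measures}, $\psi_j$ therefore enters \eqref{Stone} as a superposition of point sources of index $\gamma_j$. Proposition \ref{prop:sum} yields
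\begin{equation}\label{psibounds}
\begin{gathered}
\|e^{it\tH}\chi(\tH)\|_{L^1\to L^\infty}\les\rho_0,\qquad\|e^{it\tH}\chi(\tH)\psi_j\|_\infty\les\rho_{\gamma_j},\\
|(e^{it\tH}\chi(\tH)\psi_i,\psi_j)|\les\rho_{\gamma_i+\gamma_j}.
\end{gathered}
\end{equation}

Regard $\psi=(\psi_j)$ and $\phi=(\phi_j)$ as row vectors. For nonreal $E$ let $\tR=(\tH-E)^{-1}$, and define the symmetric matrices
\[
\bb=\psi^T\tR\psi,\qquad\bB=\phi^T\tR\psi=I+E\bb,\qquad\bC=\bb\bB^{-1}.
\]
We have $\tR\phi=\psi+E\tR\psi$, and hence $I-\phi^T\tR\phi=-E\bB$. Inserting these into $(H-E)^{-1}=\tR+\tR\phi(I-\phi^T\tR\phi)^{-1}\phi^T\tR$ gives
\begin{equation}\label{resid}
\begin{split}
(H-E)^{-1}+E^{-1}P_e=\tR&+\big[\psi\bC\psi^T-\psi\bB^{-1}\psi^T\tR-\tR\psi\bB^{-1}\psi^T\big]\\
&-E\,\tR\psi\bB^{-1}\psi^T\tR.
\end{split}
\end{equation}

We estimate the boundary values at $E\pm i0$ through their Fourier transforms $\check X(t)=\frac1{2\pi}\int e^{itE}X(E)\,dE$. Write $X\in\cA_\nu$ if $|(\chi X)^\vee|\les\rho_\nu$ for cutoffs $\chi$ supported close enough to zero. Write $X\in\cB_\nu$ if in addition $EX\in\cA_0$.

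\begin{lemma}\label{lem:alg}
Uniformly over $f\in L^1\cap L^2$ with $\|f\|_1\le1$, the boundary values from either half-plane satisfy
\[
(\tR\psi_j,f)\in\cB_{\gamma_j},\qquad\bb_{ij}\in\cA_{\gamma_i+\gamma_j},\qquad\bB^{-1}\in\cB_\gamma,\qquad\bB(0)=I.
\]
Moreover $\cB_\gamma$ is an algebra, and $\cA_\gamma\cA_\nu\subset\cA_\nu$ for $\gamma\le\nu\le4$.
\end{lemma}

\begin{proof}
Let $u$ be $\psi_j$ or $\phi_j$, and let $\chi_1$ be a small cutoff equal to one near the support of $\chi$. The function $v=\tR(1-\chi_1(\tH))u$ is analytic in $E$ near that support, with values in $L^2$. The function $(\tH-E)v=u-\chi_1(\tH)u$ is bounded, by \eqref{psibounds} at $t=0$. By local elliptic regularity $v$ is bounded, hence analytic, in $L^\infty$. So it contributes a rapidly decreasing function of $t$.

On $\chi_1(\tH)u$ we use $\tR=\pm i\int_0^\infty e^{\pm i\tau(E-\tH)}d\tau$ and \eqref{psibounds}. This gives $(\tR\psi_j,f)\in\cA_{\gamma_j}$, $(\tR\phi_j,f)\in\cA_0$ and $\bb_{ij}\in\cA_{\gamma_i+\gamma_j}$. Since $E\tR\psi_j=\tR\phi_j-\psi_j$, we get $(\tR\psi_j,f)\in\cB_{\gamma_j}$, and in particular $\bB\in\cB_\gamma$. As $\rho_2\les\la t\ra^{-3/2}$, these last functions are H\"older continuous up to the real axis. Since zero is not an eigenvalue of $\tH$, we have $E\bb\to0$ as $E\to0$ along the imaginary axis. Thus $\bB(0)=I$, and $\bb=(\bB-I)/E$ converges to its boundary values in $L^1_{\rm loc}$.

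For convolutions we use, for $|t|\ge1$,
\begin{align}
|g_1*g_2|(t)&\le\sum_{i\ne j}\int_{|\tau|\ge|t|/2}|g_i(\tau)g_j(t-\tau)|\,d\tau,\label{c1}\\
|(g_1*g_2)'|(t)&\les\sum_{i\ne j}\int_{|\tau|\ge|t|/4}\Big(|g_i'(\tau)|+\frac{|g_i(\tau)|}{|t|}\Big)|g_j(t-\tau)|\,d\tau.\label{c2}
\end{align}
The second follows by inserting a smooth partition of unity in $\tau/t$ and letting the derivative fall on the factor whose argument is large.

From \eqref{c1}, $\rho_\gamma*\rho_\nu\les\rho_\nu(t)+\rho_\gamma(t)\int_0^{|t|}\rho_\nu\les\rho_\nu(t)$. Indeed, either $\rho_\nu$ is integrable, or it is comparable to $\la t\ra^{-1}$ or $\la t\ra^{-1/2}$, while $\rho_\gamma\les\la t\ra^{-3/2}$.

Next put $\|g\|_\gamma=\sup|g|/\rho_\gamma+\sup|g'|/\rho_0$. Since $\rho_\gamma/\la t\ra\les\rho_0$, \eqref{c1} and \eqref{c2} give
\[
\|g_1*g_2\|_\gamma\les\|g_1\|_\gamma\|g_2\|_{L^1}+\|g_1\|_{L^1}\|g_2\|_\gamma.
\]
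So $\cB_\gamma$ is an algebra. Taking $g_1=g_2=g^{*m}$ shows that the spectral radius of $g$ in this norm is at most $\|g\|_{L^1}$, an argument going back to \cite{Br}. Finally, as in the usual proof of Wiener's lemma, the $L^1$ norm of $(\chi(\cdot/\eps)(\bB-I))^\vee$ tends to zero with $\eps$. The Neumann series for $\bB^{-1}$ therefore converges in $\cB_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The jump of the left side of \eqref{resid} across the real axis gives the spectral measure of $H$ with the eigenvalue at zero removed. For small support of $\chi$, Stone's formula thus expresses $e^{itH}\chi(H)P_{ac}$ through the transforms of the terms on the right.

The term $\tR$ contributes $e^{it\tH}\chi(\tH)=O(\omega)$. The last term, tested on two $L^1$ functions, is $E$ times an element of $\cB_\gamma$, so it also contributes $O(\omega)$. Let $F_t$ be the contribution of the bracket. Each of its terms has a factor $\psi$ on the left or $\psi^T$ on the right, so $F_t$ has rank at most $2r$. The $\psi_j$ are bounded and $\bC\in\cA_{2\gamma}$. Hence $\|F_t\|_{L^1\to L^\infty}\les\rho_{2\gamma}=\la t\ra^{2-k-n/2}+\omega$.
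\end{proof}

\subsection{The leading terms}
The preceding proof shows that
\begin{equation}\label{lead}
e^{itH}\chi(H)P_{ac}=\psi\,c(t)\psi^T+O(\rho_\gamma),\qquad c=-i\big(\chi(\bC_+-\bC_-)\big)^\vee,
\end{equation}
where the subscripts denote the two boundary values.

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Here $\gamma\in\{1,2\}$, and the hypothesis on $\beta$ says that $\omega(t)=o(|t|^{\gamma-n/2})$. So the error in \eqref{lead} is negligible. From $\bC=E^{-1}(I-\bB^{-1})$ we get $\bC_+-\bC_-=\bB_-^{-1}(\bb_+-\bb_-)\bB_+^{-1}$. Thus $c$ is obtained from
\[
\tilde c_{ij}(t)=(e^{it\tH}\chi(\tH)\psi_i,\psi_j)
\]
by convolving on each side with a matrix function that is $O(\rho_\gamma)$ and has integral $I$. These convolutions preserve the limits of $|t|^{n/2-\gamma}\tilde c(t)$ as $t\to\pm\infty$. To see this, use dominated convergence where the argument of the $O(\rho_\gamma)$ factor is at most $|t|/2$. The rest is $O(\rho_\gamma(t)\int_0^{|t|}\rho_{2\gamma})+o(\rho_{2\gamma}(t))=o(|t|^{\gamma-n/2})$.

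To compute these limits, write every $h_j$ as in \eqref{measures} with $|\alpha|=k\le1$. For the corresponding point sources $f$, the singularity of $R_0^\pm f$ is at most $|z-x|^{3-n}$. So \eqref{small} gives $\|W^{(\mu)}R_0^\pm f\|_Y\les\mu^\eps$. By Proposition \ref{prop:unit}(a), the spectral density of $\tilde c_{ij}$ with respect to $d\lambda$ is
\[
(2\pi)^{-n}\lambda^{n-5}\int_{S^{n-1}}\widehat h_i(\lambda e)\widehat h_j(-\lambda e)\,de+O(\lambda^{n-1-2\gamma+\eps}).
\]
As $\lambda\to0$ this equals $(2\pi)^{-n}|S^{n-1}|\lambda^{n-1-2\gamma}(\mathfrak m_{ij}+o(1))$, where
\[
\mathfrak m_{ij}=\int V\psi_i\int V\psi_j\quad(k=0),\qquad\mathfrak m_{ij}=\frac1n\int xV\psi_i\cdot\int xV\psi_j\quad(k=1).
\]
Use this on the pieces with $\Lambda^{-1}\le\mu|t|^{1/2}\le\Lambda$, and use Proposition \ref{prop:sum} with $\nu=2\gamma$ on the others. Let $|t|\to\infty$ and then $\Lambda\to\infty$. Since $\int_0^\infty e^{it\lambda^2}\lambda^{q-1}d\lambda=\frac12\Gamma(\frac q2)(-it)^{-q/2}$ as an oscillatory integral,
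\[
\tilde c_{ij}(t)=(4\pi)^{-\frac n2}\frac{\Gamma(\frac n2-\gamma)}{\Gamma(\frac n2)}\,\mathfrak m_{ij}\,(-it)^{\gamma-\frac n2}+o(|t|^{\gamma-\frac n2}).
\]
This is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Now $\omega\les\la t\ra^{1-n/2}$, so the error in \eqref{lead} is acceptable. Choose the basis so that $\int V\psi_j=0$ for $j\ge2$. By part (2), $|c_{11}|\approx|t|^{2-n/2}$ for large $|t|$. For $j\ge2$, the identity $\bC=\bB^{-1}\bb$ shows that $\bC_{j1}=\bC_{1j}\in\cA_3$. Hence $c_{1j}=c_{j1}=O(|t|^{(3-n)/2})$.

For $i,j\ge2$ write
\[
\bC_{ij}=\bb_{ij}-E\sum_{l,m}\bb_{il}(\bB^{-1})_{lm}\bb_{mj}.
\]
The first term is in $\cA_2$. Each of the three factors $X$ in the sum satisfies $X\in\cA_3$ and $EX\in\cA_1$. If $n\ge6$, then $\rho_3$ is integrable, and \eqref{c1} and \eqref{c2} bound the transform of the second term by $\rho_1$. If $n=5$, then $\rho_3\approx\la t\ra^{-1}$, and they give $\rho_1\log^2(2+|t|)$. This is $O(\la t\ra^{-3/2})$ because $\beta>2$. In both cases $c_{ij}=O(|t|^{1-n/2})$.

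The rank one matrix $(c_{i1}c_{1j}/c_{11})_{ij}$ therefore differs from $c$ by $O(|t|^{1-n/2})$ for large $|t|$. For bounded $t$ there is nothing to prove.
\end{proof}

\section{Dispersive bounds at high energy}\label{sec:high}

We prove Theorem \ref{thm:high} for $t>0$. Let $s=\frac{n-3}2=d-1$. We sum the pieces \eqref{piece} with $\nu=0$. Their partial sums converge strongly on $L^2$, so uniform kernel bounds suffice.

Finitely many $\mu$ are handled by Lemma \ref{lem:adm}(ii), so let $\mu\ge\mu_0$ with $\mu_0$ large. For complex functions $U$ put $\|U\|=\sup_z\mu^2\la z/\mu\ra^\beta|U(z)|$. Then $|U|\les\|U\|\bar w_L$ on $A_L$, where $\bar w_L=\mu^{-2}\la L/\mu\ra^{-\beta}$. Since $\beta>d+1$,
\begin{equation}\label{sums}
\sum_L\bar w_LL\les\mu^{-1},\qquad\sum_L\bar w_LL^2\les1,\qquad\sum_L\bar w_LL^{d+1}\les\mu^{d-1}.
\end{equation}
By \eqref{block} and a Neumann series, every $U$ with $\|U\|<c\mu$ is admissible, with no core and with $\kappa\les1+\|U\|$. The pieces with $T\le1$ are thus $O(\mu^n)$ and sum to $O(t^{-n/2})$. The free terms $\mu^nI_0$ sum to $O(t^{-n/2})$ as in Proposition \ref{prop:sum}.

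It remains to study $\cJ(U)=I_U-I_0$ for $T\ge1$. This is holomorphic on the ball $\|U\|<c\mu$. Let $\cJ_m$ be its homogeneous part of degree $m$, the $m$th Born term. Proposition \ref{prop:unit}(b) and Cauchy's estimates give, for $U,U'$ of norm $O(1)$,
\begin{equation}\label{Lip}
\begin{gathered}
|\cJ(U)-\cJ(U')|+|\cJ_m(U)-\cJ_m(U')|\les_m\|U-U'\|\,\cM,\\
\cM:=T^{-\frac12}\sum_L\bar w_LL\,p_Lp_L'\Theta_L.
\end{gathered}
\end{equation}

\subsection{Rough potentials}
For the sources $\delta_{\mu x}$ and $\delta_{\mu x'}$ we claim that
\begin{equation}\label{roughsum}
\sum_\mu\mu^{n-s}\cM\les t^{-n/2}.
\end{equation}
Write $L=\mu\ell$ with $\ell\in2^{\mathbb Z}$, and let $\varrho=\ell+|x|+|x'|$. By \eqref{pp}, the sum is at most a constant times
\begin{multline*}
t^{-\frac12}\sum_\ell\ell\la\ell\ra^{-\beta}\Big(\sum_{c_0t\mu\le\varrho}\mu^d\Big(\frac\ell\varrho\Big)^d+\sum_{c_0t\mu>\ell}\mu^d\Big(\frac\ell{t\mu}\Big)^n\Big)\\
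\les t^{-\frac12-d}\sum_\ell\ell^{d+1}\la\ell\ra^{-\beta}\les t^{-\frac n2}.
\end{multline*}
The operator $\la H\ra^{-s/2}$ supplies a factor $\mu^{-s}$ in each piece. So \eqref{Lip} with $U=V^{(\mu)}$ and $U'=0$ proves the first assertion of Theorem \ref{thm:high}.

\subsection{Smooth potentials}
Suppose $\la x\ra^\beta V\in C^s$. Let $U=V^{(\mu)}$ and $U_\theta=\zeta(D/\theta)U$. Here $\zeta$ is a real, even bump function supported in the unit ball and equal to one near zero. The kernel of $\zeta(D)$ is a Schwartz function whose moments of positive order vanish. Taylor's formula and Plancherel's theorem therefore give, for $\mu^{-1}\le\theta\le1$,
\begin{equation}\label{moll}
\|U_\theta\|\les1,\qquad\|U-U_\theta\|\les(\theta\mu)^{-s},\qquad\|\widehat U_\theta\|_{L^1}\les\|U\|_{L^2}\les\mu^{n/2}.
\end{equation}
For any fixed $\theta_0$, the differences $\cJ(U)-\cJ(U_{\theta_0})$ contribute $O(t^{-n/2})$, by \eqref{Lip} and \eqref{roughsum}. So the theorem follows from the next proposition. The indicator in it is nonzero for only $O(1)$ values of $\mu$, because the rescaled distance is proportional to $\mu$ while $T=t\mu^2$.

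\begin{prop}\label{prop:smooth}
There is $\theta_0=\theta_0(n)>0$ such that, for the sources $\delta_x,\delta_{x'}$, for $T\ge1$ and for large $\mu$,
\[
|\cJ(U_{\theta_0})|\les T^{-\frac n2}\big(\mu^{-\frac12}+\one_{T/4\le|x-x'|\le8T}\big).
\]
\end{prop}

We need sources of small aperture. The following lemma is proved in Section \ref{sec:ests}.

\begin{lemma}\label{lem:packet}
Let $q_1\in C_c^\infty((0,\infty))$, $q_2\in C_c^\infty(\R^{n-1})$ and $|e|=1$. Let $q(\xi)=q_1(\xi\cdot e)q_2(\xi^\perp/\theta)$, where $\xi^\perp$ is the component of $\xi$ orthogonal to $e$. For small $\theta$, $q(D)\delta_x$ is a source at $x$ with aperture $\theta$, uniformly in $x$, $e$ and $\theta$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Let $\eps=\frac1{4n}$. If $T\le\mu^{2\eps}$, then \eqref{Lip} and \eqref{sums} give $|\cJ|\les\mu^{-1}\le\mu^{-1/2}T^{-n/2}$. So assume $T\ge\mu^{2\eps}$.

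\emph{Reduction to finitely many Born terms.} On the whole ball of radius $c\mu$, Proposition \ref{prop:unit}(b) gives $|\cJ|\les\mu^{C_1}T^{-n/2}$ with $C_1=C_1(n)$. By Cauchy's estimates,
\[
|\cJ_m(U_\theta)|\les(C/\mu)^m\mu^{C_1}T^{-n/2},
\]
with constants independent of $m$. Fix an integer $m_0\geq C_1+1$. The terms with $m>m_0$ sum to $O(\mu^{-1}T^{-n/2})$. From now on $1\le m\le m_0$ and $\theta\le\theta_0$, where $m_0\theta_0$ is small.

\emph{Localization of the sources.} Let $F(E)=\pi iE^{-1/2}e^{iTE}a(\sqrt E)$, so that $I_U=(F(-\Delta+U)f,f')$ for real $U$. Take $f=q(D)\delta_x$ and $f'=q(-D)\delta_{x'}$, where $q$ is a bump function or $q\equiv1$. Write $F$ as a Fourier integral and use Duhamel's formula to differentiate in the coupling constant. This shows that $\cJ_m(U_\theta)$ is a constant multiple of
\begin{multline}\label{Dyson}
\int\prod_{j=1}^m\widehat U_\theta(\eta_j-\eta_{j-1})\,e^{ix'\cdot\eta_m}\\
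\times\Big[\int e^{i(x'-x)\cdot\xi}F^{(m)}\Big(\sum_{j=0}^m\tau_j|\xi+\eta_j|^2\Big)q(\xi)q(\xi+\eta_m)\,d\xi\Big]d\eta\,d\tau.
\end{multline}
Here $\eta_0=0$, and $\tau$ ranges over the simplex $\tau_j\ge0$, $\sum\tau_j=1$. For $q\equiv1$ this is an identity between continuous kernels.

On the support of the integrand, $|\eta_j|\le m_0\theta$ and $\frac14\le|\xi|\le3$. We have $F^{(m)}(E)=T^me^{iTE}F_m(E)$ with $F_m$ bounded in $C_c^\infty$. The phase of the inner integral therefore has gradient
\[
2T\Big(\xi-\xi_*+\sum_j\tau_j\eta_j\Big),\qquad\xi_*=\frac{x-x'}{2T}.
\]
If $|\xi_*|\notin[\frac18,4]$, take $q\equiv1$ and $\theta=\theta_0$. The gradient has size at least $cT$. By \eqref{moll} and integration by parts, \eqref{Dyson} is $O((T\mu^{n/2})^mT^{-N})$ for every $N$. This is $O((T\mu)^{-n})$, since $T\ge\mu^{2\eps}$.

Now let $\frac18\le|\xi_*|\le4$, and put $e=\xi_*/|\xi_*|$. Take $q$ as in Lemma \ref{lem:packet}, with $q_1=1$ on $[\frac1{16},5]$ and $q_2=1$ on the ball of radius $3m_0$. Then $1-q(\xi)q(\xi+\eta_m)$ vanishes for $|\xi-\xi_*|\le2m_0\theta$. Elsewhere the gradient has size at least $cT\theta$, and each integration by parts gains $(T\theta^2)^{-1}$. Hence, provided
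\begin{equation}\label{range}
\mu^{-1}\le\theta\le\theta_0,\qquad T\theta^2\ge(T\mu)^\eps,
\end{equation}
replacing $\delta_x,\delta_{x'}$ by these sources of aperture $\theta$ changes $\cJ_m(U_\theta)$ by $O((T\mu)^{-n})$. With the same sources, this is also true of $\cJ_m(U_{\theta/2})$.

\emph{Summation over angles.} Since $|x|+|x'|\ge T/4$, the new sources satisfy $p_Lp_L'\les\theta^d\min(\theta,L/T)^d$. By \eqref{sums},
\begin{equation}\label{gain}
\cM\les T^{-\frac n2}\min\big(\mu^{d-1}\theta^d,\ \mu^{-1}(T\theta^2)^d\big).
\end{equation}
For large $\mu$, $\theta_0$ satisfies \eqref{range}. Let $\theta_1$ be the least number $2^{-j}\theta_0$ that does. For $\theta=2^{-j}\theta_0>\theta_1$, \eqref{Lip}, \eqref{moll} and \eqref{gain} give, for the original sources,
\begin{align*}
|\cJ_m(U_\theta)-\cJ_m(U_{\theta/2})|&\les(\theta\mu)^{-(d-1)}\mu^{d-1}\theta^d\,T^{-\frac n2}+(T\mu)^{-n}\\
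&=\theta\,T^{-\frac n2}+(T\mu)^{-n}.
\end{align*}
There are $O(\log\mu)$ such values of $\theta$, so these terms sum to $O(T^{-n/2})$.

It remains to bound $\cJ_m(U_{\theta_1})$, by \eqref{Lip} with $U'=0$. If $\theta_1<2/\mu$, the first bound in \eqref{gain} gives $\mu^{-1}T^{-n/2}$. Otherwise $T\theta_1^2<4(T\mu)^\eps$ and $\theta_1\ge2/\mu$, which force $T\les\mu^3$. The second bound in \eqref{gain} then gives $\mu^{-1+4\eps d}T^{-n/2}\le T^{-n/2}$.
\end{proof}

\section{Spectral characterization}\label{sec:spec}

\begin{lemma}\label{lem:spec}
Let $n\ge5$. The space $\ker H$ is finite dimensional. If $\psi\in\ker H$ has order at least $l\in\{0,1,2\}$, then $\psi=-G_0V\psi$ and $|\psi|\les\la x\ra^{2-n-l}$, and $V\psi=\sum_{|\alpha|=l}\partial_x^\alpha m_\alpha$ for some finite measures $m_\alpha$.

With $\Phi$ chosen as in Section \ref{sec:low}, so that $(\phi_i,\psi_j)=\delta_{ij}$, the operator $I+(V+\Phi)G_0$ is invertible on $L^1$. Also $H+\Phi$ has no eigenvalues in some interval $(-E_1,0]$.
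\end{lemma}

\begin{proof}
Suppose $|h|\les\la x\ra^{-a}$ with $a>2$ and $a\ne n+l$. If $l\ge1$, suppose also that $a>n+l-1$ and that the moments of $h$ of order less than $l$ vanish. Subtracting the Taylor polynomial of degree less than $l$ from $y\mapsto|x-y|^{2-n}$ gives the elementary bound
\begin{equation}\label{boot}
|G_0h|\les\la x\ra^{2-\min(a,n+l)}.
\end{equation}
An eigenfunction $\psi$ is bounded by elliptic regularity, and $\psi=-G_0V\psi$ by Liouville's theorem. Each application of \eqref{boot} improves its decay by $\beta-2$, or by slightly less to avoid $a=n+l$, until the limiting rate is reached. Doing this successively for $l=0,1,2$ gives the stated decay, and shows that the moments defining the order converge. In particular $|x|^lV\psi\in L^1$. The measures $m_\alpha$ come from applying Taylor's formula with integral remainder to a test function in $\int V\psi\,\zeta$.

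Let $W=V+\Phi$. Since $\beta>2$, the operators $VG_0$ and $WG_0$ are compact on $L^1$. As $\psi\mapsto V\psi$ embeds $\ker H$ in $\ker(I+VG_0)$, the eigenspace is finite dimensional.

Suppose $h\in L^1$ and $h=-WG_0h$. Split the kernel of $G_0$ at distance one and iterate the equation. This shows that $h$ and $u=G_0h$ are bounded. By \eqref{boot}, $|u|\les\la x\ra^{2-n}$, so $u\in L^2$ and $Hu=-\Phi u$. Pairing with $\psi_j$ gives $(\phi_j,u)=0$ for all $j$. Hence $u\in\ker H$, and then $u=0$. This proves invertibility. The same pairing shows that zero is not an eigenvalue of $H+\Phi$.

Finally, $H+\Phi\ge H$ has finitely many negative eigenvalues, because $V\in L^{n/2}$.
\end{proof}

With $\Phi=0$ the same argument shows that for $n\geq 5$ zero is regular exactly when $\ker H=\{0\}$.

\subsection{Examples with slow decay}
We prove Theorem \ref{thm:sharp}. Fix $\chi_1\in C_c^\infty((\frac14,4))$ with $\chi_1(1)=1$. It suffices to prove the lower bound for $e^{itH}\chi_1(H)$. Indeed, a dilation of $V$ moves the support of $\chi_1$ into the set where $\chi=1$. Moreover, smooth compactly supported functions of $-\Delta+V$ are bounded on $L^1$ when $V$ is bounded \cite{JNa}.

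The potential will be $-\tau v^2+\eps U$, where $v$ has compact support and $U$ is an oscillating tail. Let $\mathfrak G$ be the group of permutations and sign changes of the coordinates. Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$.

\emph{Step 1: the compactly supported part.} In the regular case take $\tau_*=0$. Otherwise, first let $v$ be the indicator of the unit ball. Matching Bessel functions at $|x|=1$ shows that $-\Delta-\tau v^2$ has a zero energy eigenfunction of angular momentum $l$ exactly when $J_{l+n/2-2}(\sqrt\tau)=0$. Let $\sqrt{\tau_*}$ be the first positive zero for $l=k$. First zeros increase with the order. Bessel functions whose orders differ by one or two have no common positive zero, by the recurrence relations. So the eigenspace of $vG_0v$ for the eigenvalue $1/\tau_*$ is a single copy of $\mathcal H_k$.

The compact operator $vG_0v$ depends continuously on $v\in L^n$. So after a small change of $\tau_*$, the same is true for a radial $v\in C_c^\infty$. Outside the support of $v$ the eigenfunctions are nonzero multipoles of degree $k$. For $k\le1$ they therefore have order exactly $k$.

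\emph{Step 2: the first variation.} Let $V_*=-\tau_*v^2$, with resolvents $R_*^\pm$. We use $I_W$ with $T=t$, $a=(\pi i)^{-1}\lambda\chi_1(\lambda^2)$, and the sources $\delta_x$ and $\delta_0$, where $x=2te_1$. For $U$ supported in $|z|\ge R_1$ with $R_1$ large,
\[
\frac d{d\eps}\Big|_{\eps=0}I_{V_*+\eps U}=\int U\mathcal K_t,\qquad\mathcal K_t(z)=\sum_\pm\mp\int e^{it\lambda^2}a\,R_*^\pm(x,z)R_*^\pm(z,0)\,d\lambda.
\]
For $|z|\ge R_1$, radial symmetry gives $R_*^\pm(z,0)=\alpha^\pm(\lambda)R_0^\pm(z,0)$. The factor $\alpha^\pm$ is smooth, and it is nonzero by uniqueness for the radial equation. By \eqref{struct},
\[
R_*^\pm(x,z)=R_0^\pm(x,z)+e^{\pm i\lambda(|x|+|z|)}O(t^{-d}|z|^{-d}),
\]
with the same bound for the first $\lambda$ derivative of the amplitude. Van der Corput's lemma gives
\begin{equation}\label{Kupper}
|\mathcal K_t|\les t^{-\frac n2}|z|^{-d}\quad(R_1\le|z|\le t),\qquad|\mathcal K_t|\les t^{-\frac12}|z|^{-2d}\quad(|z|\ge4t).
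\end{equation}

Put $\Psi_y(z)=(|y-z|+|z|)^2/4t$. For $\sqrt t\le|z|\le\delta t$ with $\delta$ small, only the minus term has a stationary point, at $\lambda=1+O(\delta)$. Stationary phase gives, as $t\to\infty$,
\begin{equation}\label{Kasymp}
\mathcal K_t(z)=t^{-\frac n2}|z|^{-d}e^{-i\Psi_x(z)}\big(c_*+O(\delta)+o(1)\big),\qquad c_*\ne0.
\end{equation}

Let $\zeta_0\ge0$ be a nonzero, smooth, $\mathfrak G$-invariant function on the sphere that vanishes near the coordinate axes. Let $\zeta_1$ increase smoothly from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Define
\begin{gather*}
\zeta_t(z)=\zeta_0\Big(\frac z{|z|}\Big)\zeta_1\Big(\frac{|z|}{\sqrt t}\Big)\Big(1-\zeta_1\Big(\frac{2|z|}{\delta t}\Big)\Big),\\
U_t(z)=\zeta_t(z)|z|^{-\beta}\sum_{y\in\{\pm2te_j\}}\cos\Psi_y(z).
\end{gather*}
Then $U_t$ is $\mathfrak G$-invariant, and all derivatives of $\la z\ra^\beta U_t$ are bounded uniformly in large $t$.

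On the support of $\zeta_t$ we have $\nabla\Psi_y=z/|z|-y/|y|+O(\delta)$ and $\nabla^2\Psi_y=O(|z|^{-1})$. So all the phases $\Psi_x\pm\Psi_y$, except $\Psi_x-\Psi_x$, have gradients bounded away from zero. Integration by parts in those terms gains $|z|^{-1}\le t^{-1/2}$. Fixing $\delta$ small, we conclude from \eqref{Kasymp} that for large $t$
\[
\Big|\int U_t\mathcal K_t\Big|\gtrsim t^{-\frac n2}\int\zeta_t|z|^{-\beta-d}\,dz\gtrsim t^{-\frac n2}\int_{2\sqrt t}^{\delta t/2}\varrho^{d-\beta}\,d\varrho\gtrsim\omega(t).
\]

Let $U=\sum_iU_{t_i}$, where $t_i\to\infty$ rapidly. By \eqref{Kupper}, the terms with $j\ne i$ contribute $O(t_i^{-n/2}t_{i-1}^n+t_{i+1}^{(1-\beta)/2})$ to $\int U\mathcal K_{t_i}$. Since $t^{n/2}\omega(t)\to\infty$, this is $o(\omega(t_i))$ if the growth is fast enough. Hence $|\int U\mathcal K_{t_i}|\gtrsim\omega(t_i)$ for large $i$.

\emph{Step 3: from the first variation to the evolution.} For complex $(\tau,\eps)$ near $(\tau_*,0)$, the potential $-\tau v^2+\eps U$ is uniformly admissible with core $-\tau v^2$. This follows from the proof of Lemma \ref{lem:adm}(ii) and a Neumann series. By Proposition \ref{prop:unit}, the functions
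\[
\mathcal G_i(\tau,\eps)=\omega(t_i)^{-1}I_{-\tau v^2+\eps U},\qquad T=t_i,\quad x=2t_ie_1,
\]
are holomorphic and uniformly bounded there. Part (c) gives $\mathcal G_i(\tau,0)\to0$, and Step 2 gives $|\partial_\eps\mathcal G_i(\tau_*,0)|\ge c>0$ for large $i$. By Cauchy's estimates,
\[
\liminf_i|\mathcal G_i(\tau,\eps)|\ge c|\eps|/2
\]
on a fixed smaller neighborhood. For real parameters, $\omega(t_i)\mathcal G_i$ is a value of the continuous kernel of $e^{it_iH}\chi_1(H)$. So the lower bound holds for all real $(\tau,\eps)$ in that neighborhood with $\eps\ne0$.

\emph{Step 4: the threshold.} If $\tau=\tau_*=0$ and $\eps$ is small, zero is regular and we are done. Otherwise consider $\mathcal T_\eps=vG_0(I+\eps UG_0)^{-1}v$ on $L^2$. It is compact, self-adjoint, norm continuous in $\eps$, and commutes with $\mathfrak G$. The map $\psi\mapsto v\psi$ identifies $\ker(-\Delta-\tau v^2+\eps U)$ with $\ker(\mathcal T_\eps-1/\tau)$.

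For small $\eps$, the spectral subspace of $\mathcal T_\eps$ near $1/\tau_*$ is close to the unperturbed one, and is isomorphic to $\mathcal H_k$ as a representation of $\mathfrak G$. Choose $\tau=\tau(\eps)\to\tau_*$ so that $1/\tau$ is one of these eigenvalues. Then zero is an eigenvalue, and $\ker H$ is a subrepresentation of $\mathcal H_k$.

If $k=2$, every eigenfunction is even, so $\int xV\psi=0$. The space $\mathcal H_2$ has no nonzero $\mathfrak G$-invariant vector, so the invariant functional $\int V\psi$ vanishes too. If $k=1$, every eigenfunction is odd, so $\int V\psi=0$. For $k\le1$ the moment of order $k$ stays nonzero for small $\eps$. Indeed, with $\|v\psi\|_2=1$ the decay bounds of Lemma \ref{lem:spec} are uniform in $\eps$, so $\eps U$ contributes only $O(\eps)$ to that moment. This completes the proof of Theorem \ref{thm:sharp}.\qed

\section{Integral estimates}\label{sec:ests}

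\begin{proof}[Proof of Lemma \ref{lem:wave}]
Let $\ell^2L^p$ denote the norm $(\sum_Q\|\cdot\|_{L^p(Q)}^2)^{1/2}$. The part of the kernel with $|z-y|\les1$ is clearly bounded from $\ell^2L^1$ to $\ell^2L^\infty$. For the rest, consider
\begin{equation}\label{model}
\mathcal K(z,y)=\sum_{R}e^{\pm i\lambda|z-y|}b_R(z,y),\qquad|\partial_{z,y}^\alpha b_R|\les R^{-d-|\alpha|},
\end{equation}
where $R\geq 1$ is dyadic and $b_R$ is supported in $|z-y|\approx R$. We claim that
\begin{equation}\label{AH}
\|\one_{B_M}\mathcal K\one_{B_K}\|_{\ell^2L^1\to\ell^2L^\infty}\les(MK)^{1/2}.
\end{equation}
Derivatives of $\mathcal K$ in $z$ and $y$ again have the form \eqref{model}. So by Sobolev embedding on unit cubes it suffices to prove the $L^2\to L^2$ bound, on slightly larger cubes.

After an angular partition and a permutation of coordinates, we may assume that $|z_1-y_1|\approx R$ on the support of $b_R$. Fix $z_1$ and $y_1$, so that only $O(1)$ values of $R$ occur, and rescale the other $2d$ variables by $R$. We obtain $R^d$ times an oscillatory integral operator on $\R^{2d}$ with phase
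\[
\pm\lambda R\,(c^2+|z'-y'|^2)^{1/2},\qquad c\approx1,
\]
and a uniformly smooth amplitude supported in $|z'-y'|\les1$. The mixed Hessian of this phase is nondegenerate. H\"ormander's theorem \cite{Ho} states that such an operator, with large parameter $R$ on $\R^{m}$, has $L^2$ norm $O(R^{-m/2})$. Applying it on unit cubes, we see that the operator with $z_1,y_1$ frozen has norm $O(1)$. The Cauchy--Schwarz inequality in $y_1$ and integration in $z_1$ give \eqref{AH}.

Each $\lambda$ derivative of $\cF$ produces at worst a factor $|z-y|$, which is a symbol of size $R\les\max(M,K)$. This proves \eqref{wave1}, and also \eqref{wave2} when $K\approx M$.

If $K\ll M$, then $|z-y|\approx|z|\approx M$. The derivatives in \eqref{wave2} produce powers of
\[
|z-y|-|z|=\sum_ly_l\,\frac{y_l-2z_l}{|z-y|+|z|}.
\]
The fractions are symbols of order zero at scale $M$, and can be absorbed into $b_R$. Multiplication by $y_l$ costs $O(K)$. Now \eqref{wave2} follows from \eqref{AH}.
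\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:packet}]
Translate and rotate so that $x=0$ and $e=e_1$. Put $\varkappa=(\lambda^2-|\xi'|^2)^{1/2}\approx1$. Then
\[
\int\frac{q_1(\xi_1)e^{iz_1\xi_1}}{\xi_1^2-\varkappa^2\mp i0}\,d\xi_1=e^{iz_1\varkappa}\int\frac{q_1(\varkappa+\tau)}{2\varkappa+\tau}\,\frac{e^{iz_1\tau}}{\tau\mp i0}\,d\tau.
\]
As a function of $z_1$, the last integral is the convolution of a Schwartz function with a step function. So it is bounded, together with all its $\varkappa$ derivatives. Substituting $\xi'=\theta\eta$ gives
\[
R_0^\pm q(D)\delta_0=\theta^{2d}e^{i\lambda z_1}\int\exp\Big(i\theta z'\cdot\eta-i\theta^2z_1\frac{|\eta|^2}{\lambda+\varkappa}\Big)b(\lambda,\eta,z_1)\,d\eta,
\]
where $b$ is compactly supported in $\eta$ and uniformly smooth in $(\lambda,\eta)$. Let $C$ be large.

If $\theta^2|z_1|\le1$ or $|z'|\ge C\theta|z_1|$, integrate by parts in $\eta$. The result is $e^{i\lambda z_1}$ times an amplitude whose $\lambda$ derivatives are all $O(\theta^{2d}\la\theta z'\ra^{-n})$. In this region $|z|\les\theta^{-2}\la\theta z'\ra$.

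In the remaining region use stationary phase, with large parameter $\theta^2|z_1|$ and with $\lambda$ and $z'/(\theta z_1)$ as smooth parameters. The critical value of the full phase is $\lambda\operatorname{sgn}(z_1)|z|$. The result is $e^{i\lambda\operatorname{sgn}(z_1)|z|}$ times an amplitude whose $\lambda$ derivatives are all $O(\theta^{2d}(\theta^2|z_1|)^{-d})=O(|z_1|^{-d})$.

Let $g$ be the majorant given by these two bounds. In both regions $g\les\la z\ra^{-d}$. Every slab of unit width orthogonal to $e_1$ carries $\ell^2L^\infty$ norm $O(\theta^d)$, so $\|g\|_Z\les\theta^d$ for any position of the source. Together with \eqref{basic}, this gives $\|\one_{B_L}g\|_Z\les p_L$. The bounds for $D_0=R_0^+-R_0^-$ follow by subtraction.
\end{proof}

\end{document}
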